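# The sharp growth range for partial regularity of convex functionals on BD, BV and $W^{1,p}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be convex with $|z|^p-1\lesssim f(z)\lesssim 1+|z|^q$, where $1\le p\le q<\infty$. For functionals of the symmetric gradient or the full gradient in $\mathbb R^n$, we prove $\varepsilon$-regularity of local minimisers near every value at which $f$ is $C^2$ with positive definite Hessian, provided that $\frac1p-\frac1q\le\frac1{n-1}$. For every other pair $(p,q)$ there is an analytic integrand with positive definite Hessian that has a minimiser which is unbounded on every open set. In particular, the linear upper bound in Gmeineder's partial regularity theorem on BD can be replaced by growth of order $\frac{n-1}{n-2}$ (any finite order if $n=2$), and by no higher power. The regularity theorem extends to all first-order operators of constant rank, except at one endpoint, where it can fail.

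## 1. Introduction

### 1.1 Setting

Let $n\ge2$, let $\Omega\subset\mathbb R^n$ be open, and let $W$ be a finite-dimensional inner product space. Consider
$$\mathbb A=\sum_{j=1}^n\mathbb A_j\partial_j,\qquad \mathbb A[\xi]=\sum_{j=1}^n\xi_j\mathbb A_j,\qquad \mathbb A_j\in\operatorname{Lin}(\mathbb R^N,W).$$
We assume that $\mathbb A\neq0$ has *constant rank*, meaning that the rank of $\mathbb A[\xi]$ is the same for all $\xi\in\mathbb R^n\setminus\{0\}$. It is *elliptic* if these maps are injective. The main examples are the gradient $\nabla$ and the symmetric gradient $Eu=\frac12(\nabla u+\nabla u^{T})$.

The integrand $f:W\to[0,\infty)$ is convex and satisfies
$$L^{-1}|z|^p-L\le f(z)\le L(1+|z|^q),\qquad 1\le p\le q<\infty. \tag{1}$$
We call $z_0\in W$ *nondegenerate* if $f$ is $C^2$ near $z_0$ and $f''(z_0)$ is positive definite.

For a convex $g:W\to[0,\infty)$ and a $W$-valued measure with Lebesgue decomposition $\sigma=\sigma^a\,dx+\sigma^s$, put
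$$g(\sigma)=g(\sigma^a)\,dx+g^\infty\Big(\frac{d\sigma^s}{d|\sigma^s|}\Big)|\sigma^s|,\qquad g^\infty(\xi)=\lim_{t\to\infty}\frac{g(t\xi)}t\in[0,\infty].$$

A *variation* in an open set $D$ is a map $\varphi\in L^1(D;\mathbb R^N)$ with compact support such that $\mathbb A\varphi$ is a finite measure. A map $u\in L^1_{\rm loc}(\Omega;\mathbb R^N)$ is a *local minimiser* if $\mathbb Au$ is a Radon measure and, for every open cube $D\Subset\Omega$ and every variation $\varphi$ in $D$,
$$f(\mathbb Au)(D)<\infty,\qquad f(\mathbb Au)(D)\le f(\mathbb Au+\mathbb A\varphi)(D).$$

If $p>1$, finite energy forces $\mathbb Au\in L^p_{\rm loc}$. For $\nabla$ and $E$ we then have the usual notion of a $W^{1,p}$ local minimiser, by Korn's inequality. The local BD-minimisers of [G1] are local minimisers in the above sense.

We write $Q_r(x)=x+(-r,r)^n$, $Q_r=Q_r(0)$ and $Q=Q_1$.

### 1.2 Previously known results

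**The case $p=q$.** Anzellotti and Giaquinta [AG] proved, for $\mathbb A=\nabla$, that a local minimiser is $C^{1,\alpha}$ near every Lebesgue point of its gradient whose Lebesgue value is nondegenerate. Gmeineder [G1, Theorems 1.1 and 1.2], [G2] proved this for $\mathbb A=E$, the main case being $p=q=1$.

Strongly quasiconvex integrands of linear growth were treated in [GK1] on BV and in [G3] on BD. Operators of constant rank were treated by Li and Raiţă [LR] for $p=q>1$, and by Irving, Li and Raiţă [ILR] for $p=q=1$. The last paper lists $(p,q)$-growth as a direction for further work.

**The case $p<q$, $\mathbb A=\nabla$.** Without an upper bound on $f''$, the best range for partial regularity known to me is
$$q<\min\Big\{p+1,\ \frac{np}{n-1}\Big\}.$$
It is due to Passarelli di Napoli and Siepe [PS] for strongly convex integrands with $p\ge2$. Gmeineder and Kristensen [GK2] obtained it for relaxed minimisers of strongly quasiconvex integrals with $p\ge1$.

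With two-sided $(p,q)$-bounds on $f''$, Schäffner [S] proved partial regularity for $p\ge 2$, $n\ge3$ and $q/p<1+\frac2{n-1}$, improving on Bildhauer and Fuchs [BF]. Further gradient regularity under global conditions on $f''$ is proved in [DKK] and, on BV, in [BGS].

For scalar minimisers, Hirsch and Schäffner [HS] proved *local boundedness* when $\frac1p-\frac1q\le\frac1{n-1}$. Unbounded minimisers with a line of singularities go back to Giaquinta [Gi] and Marcellini [M].

### 1.3 New results

**Theorem A.** *Let $f$ be convex and satisfy (1), with*
$$\frac1p-\frac1q\le\frac1{n-1}. \tag{2}$$
*If $p=1$ and equality holds in (2), assume that $\mathbb A\in\{\nabla,E\}$. Then for every nondegenerate $z_0$ there is $\varepsilon_0>0$ with the following property. If $u$ is a local minimiser, $Q_R(x_0)\Subset\Omega$, and*
$$\int_{Q_R(x_0)}|(\mathbb Au)^a-z_0|^p\,dx+|(\mathbb Au)^s|(Q_R(x_0))\le\varepsilon_0R^n, \tag{3}$$
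*then $\mathbb Au\in C^{0,\alpha}_{\rm loc}(Q_{R/2}(x_0))$ for every $\alpha\in(0,1)$. If $\mathbb A$ is elliptic, then also $u\in C^{1,\alpha}_{\rm loc}(Q_{R/2}(x_0))$.*

*In particular, if $f\in C^2$ and $f''$ is everywhere positive definite, these conclusions hold on an open subset of $\Omega$ of full measure.*

Theorems 1.1 and 1.2 of [G1] follow by taking $\mathbb A=E$ and $p=q$. The next theorem shows that (2) is necessary, and that some restriction on $\mathbb A$ is needed at the endpoint.

**Theorem B.** *Assume one of the following.*

*(a) $\mathbb A\in\{\nabla,E\}$, $1\le p\le q<\infty$ and $\frac1p-\frac1q>\frac1{n-1}$.*

*(b) $n\ge3$, $p=1$, $q=\frac{n-1}{n-2}$, $N=n-1$, and $\mathbb A$ is the elliptic operator $\mathbb Au=(\operatorname{div}'u,\operatorname{curl}'u,\partial_nu)$. Here primes refer to the variables $x'=(x_1,\dots,x_{n-1})$.*

*Then there are a real-analytic $f$ satisfying (1), with $f''$ everywhere positive definite, and a local minimiser $u$ in $Q$, such that $u\notin L^q(D)$ for every nonempty open $D\subset Q$. In particular, $u$ has no regular point.*

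Thus for $\nabla$ and $E$, **partial regularity holds in the class (1) if and only if (2) holds.** The table compares this with the earlier ranges known to me that need no upper bound on $f''$.

| Case | Earlier range | Sharp range |
|---|---|---|
| $E$, $p=1$, $n\ge3$ | $q=1$ | $q\le\frac{n-1}{n-2}$ |
| $E$, $p=1$, $n=2$ | $q=1$ | $q<\infty$ |
| $\nabla$, $1\le p<n-1$ | $q<\min\{p+1,\frac{np}{n-1}\}$ | $q\le\frac{(n-1)p}{n-1-p}$ |
| $\nabla$, $p\ge n-1$ | $q<p+1$ | $q<\infty$ |

For $n=3$ the BD endpoint is $(p,q)=(1,2)$. This is the growth of energies of Hencky type, which are linear in the deviatoric strain and quadratic in its trace.

Convexity is essential to the proof. Nothing is claimed for the quasiconvex or higher-order problems of [GK2, LR, ILR].

### 1.4 Method

We use a blow-up argument, as in Evans [E]. We do not use the Euler–Lagrange equation: in the range (2), $f'(\mathbb Au)$ is not known beforehand to be integrable. Instead, both the linearised equation and the convergence of energies come from one comparison inequality (Lemma 3). Its right-hand side contains no derivative of the rough part of $u$.

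The convex-combination test map behind this inequality is familiar from local boundedness proofs. Adapting cut-off functions to good slices is an idea from [BS, HS]. The algebra in Lemma 2 follows Raiţă [R].

The BD endpoint requires a limiting inequality on hyperplanes (Lemma 5); a non-limiting Fubini theorem for BD appears in [G3]. We prove it by combining Strauss's integration along lines [St] with the $L^2$ theory of the X-ray transform. The integrands in Theorem B are of the anisotropic type used in [Gi, M].

## 2. Preliminaries

In Sections 2–5 we assume the hypotheses of Theorem A and fix $z_0$. We make two normalisations.

- We assume $q>p$. If $q=p$, we increase $q$ slightly, keeping (2) strict.
- We give $W$ the inner product $\frac12f''(z_0)$. This changes only constants.

For $\gamma\ge1$ let $V_\gamma(t)=t^2$ on $[0,1]$ and $V_\gamma(t)=t^\gamma$ on $[1,\infty)$. This function is increasing, and
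$$V_\gamma(bt)\le b^{\max\{2,\gamma\}}V_\gamma(t)\quad(b\ge1),\qquad V_\gamma(t+t')\le C\big(V_\gamma(t)+V_\gamma(t')\big). \tag{4}$$
For a measure $\sigma$ put
$$\mathcal V(\sigma)=V_p(|\sigma^a|)\,dx+|\sigma^s|.$$
For $z$ near $z_0$ put $f_z(\xi)=f(z+\xi)-f(z)-f'(z)\cdot\xi$.

**Lemma 1.** *There are $\rho>0$ and $\Lambda\ge1$ such that every $z$ with $|z-z_0|\le\rho$ is nondegenerate and satisfies*
$$\Lambda^{-1}V_p(|\xi|)\le f_z(\xi)\le\Lambda V_q(|\xi|)\qquad(\xi\in W).$$
*Consequently $\mathcal V(\sigma)\le\Lambda f_z(\sigma)$ for every measure $\sigma$.*

*Proof.* Choose $\rho\le1$ such that $f$ is $C^2$ with $\mathrm{Id}\le f''\le3\,\mathrm{Id}$ on $\overline B_{2\rho}(z_0)$. Then $\frac12|\xi|^2\le f_z(\xi)\le\frac32|\xi|^2$ for $|\xi|\le\rho$. By convexity, $f_z(\xi)\ge\frac\rho2|\xi|$ for $|\xi|\ge\rho$. Since $f$ is locally bounded, both inequalities follow for $\xi$ in any bounded set.

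For large $|\xi|$, the upper bound follows from (1). So does the lower bound if $p>1$, and for $p=1$ it has just been proved. Finally, the lower bound gives $f_z^\infty(\xi)\ge\Lambda^{-1}|\xi|$, which handles singular parts. ∎

Let $I\beta(x)=\int|x-y|^{1-n}\,d\beta(y)$ be the Riesz potential. Fix $s\in(1,\frac n{n-1})$. Then $s<2$, and we define $s_1>2$ by $\frac1{s_1}=\frac1s-\frac12$. The kernel belongs to $L^s_{\rm loc}$. For nonnegative measures $\beta$ and functions $a$ on $Q$, extended by zero, Young's inequality gives
$$\|I\beta\|_{L^s(Q)}\le C\beta(Q),\qquad\|Ia\|_{L^{s_1}(Q)}\le C\|a\|_{L^2},\qquad\|Ia\|_{L^\infty(Q)}\le C\|a\|_{L^\infty}. \tag{5}$$

We also use a standard interior estimate. Let $P$ be a homogeneous scalar polynomial with no zero in $\mathbb R^n\setminus\{0\}$. If a distribution $h$ solves $P(\partial)h=0$ in $D$, then $h$ is smooth, and for $D'\Subset D$,
$$\|h\|_{C^1(\overline{D'})}\le C\sup\big\{|\langle h,\psi\rangle|:\psi\in C_c^\infty(D),\ \|\psi\|_{C^1}\le1\big\}. \tag{6}$$
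Indeed, let $\Gamma$ be a fundamental solution, which is smooth away from $0$. Let $\chi$ be a cut-off with small support that equals $1$ near $0$. Then $P(\partial)((1-\chi)\Gamma)$ is a test function, and $h$ equals its convolution with this function near $\overline{D'}$.

Write $\mathbb A^T=\sum_j\mathbb A_j^*\partial_j$.

**Lemma 2.** *There are a scalar polynomial $P$ as above, a matrix polynomial $\mathcal R$, and a kernel $K$ that is smooth off the origin and homogeneous of degree $1-n$, with the following properties.*

*(i) $\mathcal R(\partial)(\mathbb Au-z)=0$ for every distribution $u$ and every constant $z\in W$.*

*(ii) If $\mathcal R(\partial)\mu=0$ and $\mathbb A^T\mu=0$ in an open set, then $P(\partial)\mu=0$ there.*

*(iii) Let $\mu$ be a finite measure on $Q$, extended by zero, with $\mathcal R(\partial)\mu=0$ in $Q$. Then $H=\mu-\mathbb A(K*\mu)$ is smooth in $Q$, and $\|H\|_{C^1(\overline Q_{3/4})}\le C|\mu|(Q)$.*

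*(iv) If measures $\mu_k$ supported in $\overline Q$ converge weakly\* to $\mu$, then $K*\mu_k\to K*\mu$ in $L^1_{\rm loc}(\mathbb R^n)$.*

*(v) If $\mathbb A$ is elliptic, then $\varphi=K*\mathbb A\varphi$ for every compactly supported $\varphi$.*

*Proof.* Let $\ell\ge1$ be the rank of $\mathbb A[\xi]$ and let $M(\xi)=\mathbb A[\xi]\mathbb A[\xi]^*$. The characteristic polynomial of $M(\xi)$ has the form
$$t^{\dim W-\ell}\big(t^\ell+c_1(\xi)t^{\ell-1}+\dots+c_\ell(\xi)\big).$$
Each $c_j$ is a homogeneous polynomial of degree $2j$, and $c_\ell(\xi)\ne0$ for real $\xi\ne0$. With $c_0=1$, set
$$P=c_\ell,\qquad S=-\sum_{j=0}^{\ell-1}c_jM^{\ell-1-j},\qquad\mathcal R=P\,\mathrm{Id}-MS=P\,\mathrm{Id}-SM.$$
The matrix $\mathcal R(\xi)$ annihilates the eigenvectors of $M(\xi)$ with nonzero eigenvalue. These span the range of $\mathbb A[\xi]$, so $\mathcal R(\xi)\mathbb A[\xi]=0$. As $\mathcal R$ is homogeneous of degree $2\ell>0$, (i) follows. The identity $P(\partial)=\mathcal R(\partial)+S(\partial)\mathbb A\mathbb A^T$ gives (ii).

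Define $K$ by $\widehat K(\xi)=\mathbb A^T[i\xi]S(i\xi)/P(i\xi)$. This multiplier is smooth off the origin and homogeneous of degree $-1$. Hence $K$ is smooth off the origin and homogeneous of degree $1-n$. In particular,
$$|K*\mu|\le CI|\mu|. \tag{7}$$

In (iii) we have $P(\partial)H=P(\partial)\mu-M(\partial)S(\partial)\mu=\mathcal R(\partial)\mu=0$ in $Q$. By (5) and (7), $|\langle H,\psi\rangle|\le C|\mu|(Q)\|\psi\|_{C^1}$ for $\psi\in C_c^\infty(Q)$. Now apply (6).

Statement (iv) holds for continuous kernels by dominated convergence. It follows for $K$ by approximating $K$ in $L^1_{\rm loc}$.

Finally, $\mathcal R(\xi)\mathbb A[\xi]=0$ gives $\mathbb A[i\xi]\widehat K(\xi)\mathbb A[i\xi]=\mathbb A[i\xi]$. If $\mathbb A$ is elliptic, then $\widehat K(\xi)\mathbb A[i\xi]=\mathrm{Id}$, which is (v). ∎

Minimality is used only through the next lemma.

**Lemma 3 (comparison).** *Let $g:W\to[0,\infty)$ be convex. Let $\mu$ be a finite measure on $Q$ such that $g(\mu)(Q)<\infty$ and $g(\mu)(Q)\le g(\mu+\mathbb A\varphi)(Q)$ for all variations $\varphi$ in $Q$. Suppose that $\mu=\mathbb Aw+H\,dx$ in $Q$, with $w,H\in L^1_{\rm loc}(Q)$. Then for every Lipschitz $\eta:Q\to[0,1]$ with compact support,*
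$$\int\eta\,dg(\mu)\le\int_{\{\eta>0\}}\eta\;g\Big(H-\frac{\mathbb A[\nabla\eta]w}{\eta}\Big)\,dx.$$

*Proof.* The map $\varphi=-\eta w$ is a variation, and
$$\mu+\mathbb A\varphi=(1-\eta)\mu+\big(\eta H-\mathbb A[\nabla\eta]w\big)\,dx.$$
We have $\nabla\eta=0$ a.e. on $\{\eta=0\}$. Use convexity of $g$ on the absolutely continuous part and homogeneity of $g^\infty$ on the singular part. This gives
$$g(\mu)(Q)\le g(\mu+\mathbb A\varphi)(Q)\le\int(1-\eta)\,dg(\mu)+\int_{\{\eta>0\}}\eta\,g\Big(H-\frac{\mathbb A[\nabla\eta]w}\eta\Big)dx.$$
Subtract the first term on the right, which is finite. ∎

## 3. Estimates on hyperplanes

For measurable $h$ on $Q$ define
$$\|h\|_{p,q}^p=\sum_{i=1}^n\int_{-1}^1\|h\|_{L^q(Q\cap\{x_i=t\})}^p\,dt.$$
By the *endpoint case* we mean $p=1$ with equality in (2), that is, $n\ge3$, $p=1$ and $q=\frac{n-1}{n-2}$.

**Lemma 4.** *Suppose we are not in the endpoint case. If $p>1$, then $\|I\beta\|_{p,q}\le C\|\beta\|_{L^p}$ for $0\le\beta\in L^p(Q)$. If $p=1$, then $\|I\beta\|_{1,q}\le C\beta(Q)$ for finite measures $\beta\ge0$ on $Q$.*

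*Proof.* Let $p>1$. The derivatives of $I\beta$ are multiples of the Riesz transforms of $\beta$, so $\|I\beta\|_{W^{1,p}(Q)}\le C\|\beta\|_{L^p}$. By (2) and $q<\infty$, $W^{1,p}$ embeds in $L^q$ on $(n-1)$-dimensional cubes. Apply this on almost every slice and use Fubini's theorem.

Let $p=1$. Then $\kappa=(n-1)(1-\frac1q)$ lies in $(0,1)$. By scaling, the $L^q$ norm of $|x|^{1-n}$ on the hyperplane $\{x_i=t\}$ equals $C|t|^{-\kappa}$. Minkowski's inequality gives
$$\|I\beta\|_{L^q(\{x_i=t\})}\le C\int|t-y_i|^{-\kappa}\,d\beta(y).$$
Integrate over $t\in(-1,1)$. ∎

In the endpoint case $\kappa=1$, and this argument fails. We cannot use the Sobolev inequality on slices either, since $Ev$ does not control $\nabla v$ in $L^1$ (Ornstein's non-inequality). The next lemma is the substitute. With $a=0$ it states that $\|v\|_{1,\frac{n-1}{n-2}}\le C|Ev|(\mathbb R^n)$.

**Lemma 5.** *Let $n\ge3$, $q=\frac{n-1}{n-2}$ and $\mathbb A\in\{\nabla,E\}$. There is $C_*$ with the following property. Let $v\in L^1(\mathbb R^n;\mathbb R^N)$, let $a\ge0$ be a bounded function, and let $\beta\ge0$ be a finite measure, all compactly supported. If $|\mathbb Av|\le a\,dx+\beta$, then*
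$$\big\|(|v|-C_*Ia)_+\big\|_{1,q}\le C_*\,\beta(\mathbb R^n).$$

*Proof.* The hypothesis is preserved by mollification. The mollified $v$ and $Ia$ converge almost everywhere, so the conclusion passes to the limit by Fatou's lemma. We may therefore assume that $v$, $a$ and $\beta$ are smooth.

*A pointwise bound.* For $\theta\in\mathbb S^{n-1}$ let $X_\theta\psi(x)=\int_{\mathbb R}\psi(x+t\theta)\,dt$. If $\mathbb A=E$, then
$$\frac d{dt}\big(\theta\cdot v(x+t\theta)\big)=\theta\cdot Ev(x+t\theta)\,\theta,$$
so $|\theta\cdot v|\le C(X_\theta a+X_\theta\beta)$. If $\mathbb A=\nabla$, the same bound holds for $|v|$ itself.

Take square roots and integrate in $\theta$. We have $\int_{\mathbb S^{n-1}}|\theta\cdot v|^{1/2}d\theta=c_n|v|^{1/2}$ and $\int_{\mathbb S^{n-1}} X_\theta a\,d\theta=2Ia$. By Cauchy–Schwarz, in both cases,
$$|v|^{1/2}\le C(Ia)^{1/2}+Ch,\qquad h:=\int_{\mathbb S^{n-1}}(X_\theta\beta)^{1/2}\,d\theta.$$
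Hence $|v|\le CIa+Ch^2$. By symmetry of the coordinates, it remains to prove
$$\int_{\mathbb R}\|h(\cdot,t)\|_{L^{2q}(\mathbb R^{n-1})}^2\,dt\le C\|\beta\|_{L^1}. \tag{8}$$

*Proof of (8).* Let $\psi\in C_c^\infty(\mathbb R^n)$. The function $X_\theta\beta$ is constant in the direction $\theta$, and its integral over $\theta^\perp$ is $\|\beta\|_{L^1}$. Therefore
$$\Big|\int h\psi\,dx\Big|^2=\Big|\int_{\mathbb S^{n-1}}\int_{\theta^\perp}(X_\theta\beta)^{1/2}X_\theta\psi\,dy\,d\theta\Big|^2\le C\|\beta\|_{L^1}\int_{\mathbb S^{n-1}}\int_{\theta^\perp}|X_\theta\psi|^2\,dy\,d\theta.$$
The Fourier transform of $X_\theta\psi$ on $\theta^\perp$ is the restriction of $\widehat\psi$ to $\theta^\perp$. By Plancherel's theorem, the last double integral is a constant multiple of
$$\int_{\mathbb S^{n-1}}\int_{\theta^\perp}|\widehat\psi|^2=C\int_{\mathbb R^n}\frac{|\widehat\psi(\xi)|^2}{|\xi|}\,d\xi\le C\int_{\mathbb R^n}\frac{|\widehat\psi(\xi)|^2}{|\xi'|}\,d\xi=C\int_{\mathbb R}\|\psi(\cdot,t)\|^2_{\dot H^{-1/2}(\mathbb R^{n-1})}\,dt.$$
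Since $n-1\ge2$ and $2q=\frac{2(n-1)}{n-2}$, the Sobolev embedding $\dot H^{1/2}(\mathbb R^{n-1})\subset L^{2q}(\mathbb R^{n-1})$ holds. Its dual form gives
$$\Big|\int h\psi\,dx\Big|^2\le C\|\beta\|_{L^1}\int_{\mathbb R}\|\psi(\cdot,t)\|^2_{L^{(2q)'}(\mathbb R^{n-1})}\,dt.$$
Now (8) follows by duality of mixed-norm Lebesgue spaces. ∎

## 4. The blow-up

**Proposition 6.** *Let $u_k$ be local minimisers in neighbourhoods of $\overline Q$. Let $z_k\to z_0$ and $0<\lambda_k\to0$. Let $\sigma_k$ be the restriction of $\mathbb Au_k-z_k\,dx$ to $Q$, extended by zero, and suppose that*
$$\mathcal V(\sigma_k)(Q)\le\Theta\lambda_k^2.$$
*Then the measures $\mu_k=\sigma_k/\lambda_k$ have bounded mass. If they converge weakly\* to $\mu$, then:*

*(a) $\mu\in L^2(Q)$, $\|\mu\|_{L^2}^2\le\Theta$, and $P(\partial)\mu=0$ in $Q_{1/2}$;*

*(b) for every $\tau\in(0,\frac18]$, with $\Lambda$ from Lemma 1,*
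$$\limsup_{k\to\infty}\lambda_k^{-2}\,\mathcal V(\sigma_k)(Q_\tau)\le\Lambda\int_{Q_{2\tau}}|\mu|^2\,dx.$$

*Proof.* Constants $C$ are independent of $k$, and $k$ is always large.

**Step 0: rescaling and splitting.** Let $g_k(\xi)=\lambda_k^{-2}f_{z_k}(\lambda_k\xi)$. Every variation satisfies $\mathbb A\varphi(Q)=0$, so subtracting an affine function from the integrand does not affect minimality. Hence $g_k$ and $\mu_k$ satisfy the finiteness and minimality hypotheses of Lemma 3. By Taylor's formula and our choice of inner product,
$$g_k(\xi)=(1+o(1))|\xi|^2\quad\text{uniformly for }|\xi|\le\lambda_k^{-1/2}. \tag{9}$$

Write $\sigma_k=\lambda_ka_k\,dx+\beta_k$, where $\lambda_ka_k=\sigma_k^a\mathbf 1_{\{|\sigma_k^a|\le1\}}$. Then
$$\|a_k\|_{L^2}^2\le\Theta,\qquad\lambda_k|a_k|\le1,\qquad|\beta_k|(Q)\le\Theta\lambda_k^2,\qquad\|\beta_k\|_{L^p}^p\le\Theta\lambda_k^2\ \text{ if }p>1. \tag{10}$$
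So $\mu_k$ has bounded mass. From now on let $\mu_k\to\mu$ weakly\*. By (10), $a_k\rightharpoonup\mu$ in $L^2$ and $\|\mu\|^2_{L^2}\le\Theta$. By Lemma 2(i), $\mathcal R(\partial)\mu_k=\mathcal R(\partial)\mu=0$ in $Q$.

Put
$$w_k=K*\mu_k,\qquad w=K*\mu,\qquad H_k=\mu_k-\mathbb Aw_k,\qquad H=\mu-\mathbb Aw.$$
By Lemma 2(iii), (iv) and the Arzelà–Ascoli theorem,
$$w_k\to w\ \text{ in }L^1(Q),\qquad H_k\to H\ \text{ uniformly on }\overline Q_{3/4}. \tag{11}$$
Moreover, $w\in L^2(Q)$ and $\mathbb Aw=\mu-H\in L^2(Q_{3/4})$.

**Step 1: a majorant for $w_k$.** For a large fixed constant $C_0$, define on $Q$
$$\tilde a_k=(1+|a_k|+I|a_k|)\mathbf 1_Q,\qquad Y_k=C_0I\tilde a_k,\qquad U_k=\lambda_k(|w_k|-Y_k)_+\mathbf 1_{Q_{1/2}}.$$
Thus $|w_k|\le Y_k+\lambda_k^{-1}U_k$ on $Q_{1/2}$. We claim that
$$\|Y_k\|_{L^{s_1}(Q)}\le C,\qquad\lambda_kY_k\le C,\qquad\|U_k\|_{L^s(Q)}\le C\lambda_k^2,\qquad\|U_k\|_{p,q}^p\le C\lambda_k^2. \tag{12}$$

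The first two bounds follow from (5) and (10). By (7),
$$|w_k|\le CI|a_k|+C\lambda_k^{-1}I|\beta_k|.$$
So $U_k\le CI|\beta_k|$ if $C_0$ is large. This gives the third bound by (5). Outside the endpoint case it also gives the fourth, by Lemma 4 and (10).

In the endpoint case choose $\chi\in C_c^\infty(Q_{3/4};[0,1])$ with $\chi=1$ on $Q_{1/2}$. From $\mathbb A(\chi w_k)=\chi\mu_k-\chi H_k+\mathbb A[\nabla\chi]w_k$ we get
$$|\mathbb A(\chi w_k)|\le C\tilde a_k\,dx+C\lambda_k^{-1}\big(|\beta_k|+\mathbf 1_QI|\beta_k|\,dx\big).$$
The last term has mass at most $C\lambda_k$. For large $C_0$, Lemma 5 applied to $\chi w_k$ gives $\|U_k\|_{1,q}\le C\lambda_k^2$. This proves (12).

**Step 2: good slices.** Let
$$G_k=\Big\{t\in(-1,1):\ \sum_{i=1}^n\|U_k\|^p_{L^q(Q\cap\{x_i=t\})}\le\lambda_k^{1+p/q}\Big\},$$
$$\Sigma_k=\{x\in Q:\ x_i\in G_k\text{ for some }i\}.$$
By (12), Chebyshev's inequality and $q>p$,
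$$|(-1,1)\setminus G_k|\le C\lambda_k^{1-p/q}\to0.$$
By Fubini's theorem, $\int_{\Sigma_k}U_k^q\,dx\le2n\lambda_k^{1+q/p}$. Since $V_q(t)\le t^s+t^q$, it follows that
$$\lambda_k^{-2}\int_{\Sigma_k}V_q(U_k)\,dx\le C\lambda_k^{2s-2}+2n\lambda_k^{q/p-1}\to0. \tag{13}$$
No compactness of the embedding on slices is used here. This is why equality is allowed in (2).

**Step 3: cut-offs that vary only on good slices.** Fix $\zeta\in C_c^\infty(Q_{1/2};[0,1])$. For $x\in Q$ put
$$\phi_k(t)=\int_0^t\mathbf 1_{G_k},\qquad\Phi_k(x)=(\phi_k(x_1),\dots,\phi_k(x_n)),\qquad\zeta_k=\zeta\circ\Phi_k.$$
Then $\Phi_k\to\mathrm{id}$ uniformly, and $\partial_i\zeta_k(x)=(\partial_i\zeta)(\Phi_k(x))\mathbf 1_{G_k}(x_i)$ almost everywhere. Consequently:

- $\zeta_k$ is Lipschitz, has compact support in $Q_{1/2}$, and converges uniformly to $\zeta$;
- $|\nabla\zeta_k|\le C$, and $\nabla\zeta_k\to\nabla\zeta$ in measure;
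- $\nabla\zeta_k=0$ almost everywhere outside $\Sigma_k$.

Set $m=q+2$.

**Step 4: the upper bound.** Fix $v\in C^\infty(\mathbb R^n;\mathbb R^N)$. Apply Lemma 3 with $\eta=\zeta_k^m$ to the decomposition $\mu_k=\mathbb A(w_k-v)+(H_k+\mathbb Av)\,dx$. This gives
$$\int\zeta_k^m\,dg_k(\mu_k)\le\int T_k\,dx,\qquad T_k=\zeta_k^m\,g_k\Big(H_k+\mathbb Av+\frac m{\zeta_k}\mathbb A[\nabla\zeta_k](v-w_k)\Big),$$
where $T_k=0$ on $\{\zeta_k=0\}$.

By Steps 1 and 3, the argument of $g_k$ has norm at most
$$C\zeta_k^{-1}\big(1+Y_k+\lambda_k^{-1}U_k\mathbf 1_{\Sigma_k}\big).$$
We use Lemma 1, then (4) together with $m-\max\{2,q\}\ge1$, and finally the boundedness of $\lambda_k(1+Y_k)$. The result is
$$0\le T_k\le C\zeta_k\lambda_k^{-2}\Big[V_q\big(\lambda_k(1+Y_k)\big)+V_q(U_k)\mathbf 1_{\Sigma_k}\Big]\le C\zeta_k\Big[(1+Y_k)^2+\lambda_k^{-2}V_q(U_k)\mathbf 1_{\Sigma_k}\Big].$$
The last bracket is bounded in $L^1(Q)$ and equi-integrable, by (12), $s_1>2$ and (13).

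In particular, $\int_{\{\zeta=0\}}T_k\,dx\le C\|\zeta_k-\zeta\|_\infty\to0$. On $\{\zeta>0\}$, the functions $T_k$ converge in measure by (9), (11) and Step 3. Vitali's convergence theorem yields
$$\limsup_{k\to\infty}\int\zeta_k^m\,dg_k(\mu_k)\le\int\zeta^{m-2}\big|\zeta(H+\mathbb Av)+m\,\mathbb A[\nabla\zeta](v-w)\big|^2dx.$$

The left side does not depend on $v$. Let $\psi\in C_c^\infty(Q_{1/2};\mathbb R^N)$ be supported in $\{\zeta=1\}$, so that $\mathbb A[\nabla\zeta]\psi=0$. Take $v=w^\delta+\psi$, where $w^\delta$ is a mollification of $w$. As $\delta\to0$, we have $w^\delta\to w$ and $\mathbb Aw^\delta\to\mu-H$ in $L^2(Q_{1/2})$. Hence
$$\limsup_{k\to\infty}\int\zeta_k^m\,dg_k(\mu_k)\le\int\zeta^m|\mu+\mathbb A\psi|^2\,dx. \tag{14}$$

**Step 5: the lower bound.** Let $F_k=\{x\in Q:|\mu_k^a(x)|\le\lambda_k^{-1/2}\}$. On $Q\setminus F_k$ we have $V_p(|\sigma_k^a|)\ge\lambda_k$, so $|Q\setminus F_k|\le\Theta\lambda_k\to0$. On $F_k$ we have $\mu_k^a=a_k$.

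The factors $\zeta_k^{m/2}\mathbf 1_{F_k}$ are bounded and converge in measure to $\zeta^{m/2}$. Therefore $\zeta_k^{m/2}\mathbf 1_{F_k}a_k\rightharpoonup\zeta^{m/2}\mu$ in $L^2$. By $g_k\ge0$ and (9),
$$\liminf_{k\to\infty}\int\zeta_k^m\,dg_k(\mu_k)\ge\liminf_{k\to\infty}\int_{F_k}\zeta_k^m|a_k|^2\,dx\ge\int\zeta^m|\mu|^2\,dx. \tag{15}$$

**Step 6: conclusion.** Given $\psi\in C_c^\infty(Q_{1/2};\mathbb R^N)$, choose $\zeta$ equal to $1$ on its support. Combine (15) with (14) for $t\psi$. This gives
$$0\le2t\int\mu\cdot\mathbb A\psi\,dx+t^2\int|\mathbb A\psi|^2\,dx\qquad\text{for all }t\in\mathbb R.$$
So $\mathbb A^T\mu=0$ in $Q_{1/2}$, and Lemma 2(ii) gives (a).

For (b), choose $\zeta\in C_c^\infty(Q_{2\tau};[0,1])$ equal to $1$ on $Q_{3\tau/2}$. Then $\zeta_k=1$ on $Q_\tau$ for large $k$. By Lemma 1,
$$\lambda_k^{-2}\mathcal V(\sigma_k)(Q_\tau)\le\Lambda\int\zeta_k^m\,dg_k(\mu_k).$$
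Now apply (14) with $\psi=0$. ∎

## 5. Proof of Theorem A

For a local minimiser $u$ and $Q_r(x)\Subset\Omega$, define the excess
$$e_u(x,r,z)=r^{-n}\,\mathcal V(\mathbb Au-z\,dx)(Q_r(x)).$$

**Lemma 7.** *Let $\alpha\in(0,1)$. There are $\tau\in(0,\frac18]$ and $\varepsilon_1,C_1>0$ with the following property. Suppose that $u$ is a local minimiser, $Q_r(x)\Subset\Omega$, and*
$$|z-z_0|\le\varepsilon_1,\qquad0<\lambda\le\varepsilon_1,\qquad e_u(x,r,z)\le\lambda^2.$$
*Then there is $z'\in W$ with $|z'-z|\le C_1\lambda$ and $e_u(x,\tau r,z')\le\tau^{2\alpha}\lambda^2$.*

*Proof.* By (6) there is $C_1$ such that $|\mu|+|\nabla\mu|\le C_1$ on $Q_{1/4}$ whenever $\|\mu\|_{L^2(Q)}\le1$ and $P(\partial)\mu=0$ in $Q_{1/2}$. Put $C_2=4^{n+1}n\Lambda C_1^2$. Choose $\tau\le\frac18$ with $C_2\tau^2<\tau^{2\alpha}$.

Suppose that no $\varepsilon_1$ works. Rescale the counterexamples by $u\mapsto r^{-1}u(x+r\,\cdot)$. We obtain local minimisers $u_k$, points $z_k\to z_0$ and numbers $\lambda_k\to0$ such that $e_{u_k}(0,1,z_k)\le\lambda_k^2$, but
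$$e_{u_k}(0,\tau,z')>\tau^{2\alpha}\lambda_k^2\quad\text{whenever }|z'-z_k|\le C_1\lambda_k. \tag{16}$$
Pass to a subsequence for which the measures $\mu_k$ of Proposition 6 converge weakly\* to some $\mu$. By part (a) with $\Theta=1$, we have $|\mu|+|\nabla\mu|\le C_1$ on $Q_{1/4}$.

Let $z_k'=z_k+\lambda_k\mu(0)$. By (4), $e_{u_k}(0,1,z_k')\le C\lambda_k^2$. So Proposition 6 also applies with $z_k'$ in place of $z_k$, and the limit on $Q$ is now $\mu-\mu(0)$. Part (b) gives
$$\limsup_{k\to\infty}\lambda_k^{-2}e_{u_k}(0,\tau,z_k')\le\Lambda\tau^{-n}\int_{Q_{2\tau}}|\mu-\mu(0)|^2\,dx\le C_2\tau^2<\tau^{2\alpha}.$$
This contradicts (16). ∎

*Proof of Theorem A.* First fix $\alpha\in(0,1)$ and allow $\varepsilon_0$ to depend on it. Choose $\lambda\in(0,\min\{1,\varepsilon_1\}]$ with
$$\frac{C_1\lambda}{1-\tau^\alpha}\le\min\{\varepsilon_1,\rho\}.$$
Since $V_p(t)\le t+t^p$, Hölder's inequality and (3) give, for small $\varepsilon_0$,
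$$e_u(x,R/2,z_0)\le C(\varepsilon_0^{1/p}+\varepsilon_0)\le\lambda^2\qquad\text{for all }x\in Q_{R/2}(x_0).$$

Let $r_j=\tau^jR/2$. By induction, Lemma 7 gives points $z^j(x)$, starting from $z^0(x)=z_0$, with
$$|z^{j+1}(x)-z^j(x)|\le C_1\tau^{\alpha j}\lambda,\qquad e_u(x,r_j,z^j(x))\le\tau^{2\alpha j}\lambda^2.$$
The choice of $\lambda$ keeps all $z^j(x)$ within distance $\min\{\varepsilon_1,\rho\}$ of $z_0$, so the induction continues.

For $0<\delta\le1$ and $t\ge0$ we have $t\le\delta+V_p(t)/\delta$. Taking $\delta=\tau^{\alpha j}\lambda$ gives
$$|\mathbb Au-z^j(x)\,dx|(Q_{r_j}(x))\le(2^n+1)\lambda\,\tau^{\alpha j}r_j^n.$$
Hence, for all $x\in Q_{R/2}(x_0)$ and $0<r\le R/2$,
$$\inf_{z\in W}|\mathbb Au-z\,dx|(Q_r(x))\le Cr^n(r/R)^\alpha.$$

Thus $|(\mathbb Au)^s|$ has Lebesgue density zero at every point of $Q_{R/2}(x_0)$, and so it vanishes there. Campanato's criterion gives $\mathbb Au\in C^{0,\alpha}_{\rm loc}(Q_{R/2}(x_0))$. Moreover, $\mathbb Au(x)=\lim_jz^j(x)$ lies within distance $\rho$ of $z_0$, and is therefore nondegenerate.

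Now fix $\varepsilon_0$ as the constant for $\alpha=\frac12$. Let $x\in Q_{R/2}(x_0)$ and let $\alpha\in(0,1)$ be arbitrary. Since $\mathbb Au$ is continuous at $x$, the result just proved applies on small cubes centred at $x$, with the nondegenerate point $\mathbb Au(x)$ in place of $z_0$. This gives every exponent $\alpha<1$ on the same cube $Q_{R/2}(x_0)$.

Let $\mathbb A$ be elliptic and $\chi\in C_c^\infty(Q_{R/2}(x_0))$. By Lemma 2(v),
$$\chi u=K*(\chi\mathbb Au)+K*(\mathbb A[\nabla\chi]u).$$
The first term is locally $C^{1,\alpha}$ by the Schauder estimate for singular integrals. The second is smooth in the interior of $\{\chi=1\}$. Hence $u\in C^{1,\alpha}_{\rm loc}(Q_{R/2}(x_0))$.

Finally, suppose every point of $W$ is nondegenerate. By the differentiation theorem for measures, for almost every $x_0$ condition (3) holds with $z_0=(\mathbb Au)^a(x_0)$ and small $R$. The union of the corresponding cubes $Q_{R/2}(x_0)$ is open and has full measure. ∎

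## 6. Proof of Theorem B

In both cases $n\ge3$, $q>1$, and $\mathbb A$ is elliptic. There are linear maps $T$ and $\Pi$ such that
$$T\mathbb Au=\partial_n(\Pi u)\quad\text{for all }u.$$
In case (a), $\Pi u=u_N$ and $Tz=z_{Nn}$, where $N=n$ if $\mathbb A=E$. In case (b), $\Pi$ is the identity and $T$ selects the last block. Put
$$f(z)=(1+|z|^2)^{p/2}+(1+|Tz|^2)^{q/2}.$$
This function is analytic and satisfies (1). Its first term has positive definite Hessian, also for $p=1$, and its second term is convex.

**The boundary datum.** We construct $u_0=u_0(x')\in L^1(Q_2;\mathbb R^N)$ such that
$$f(\mathbb Au_0)(Q_2)<\infty,\qquad\Pi u_0\notin L^q(D)\ \text{ for every nonempty open }D\subset Q. \tag{17}$$
Since $u_0$ does not depend on $x_n$, we will have $T\mathbb Au_0=0$. Let $(y_j)_{j\ge1}$ be dense in $(-1,1)^{n-1}$.

In case (a), let $\gamma=\frac{n-1}q$ and
$$u_0(x')=\sum_j2^{-j}|x'-y_j|^{-\gamma}\,e_N.$$
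The assumption $\frac1p-\frac1q>\frac1{n-1}$ says exactly that $(\gamma+1)p<n-1$. So the series converges in $W^{1,p}(Q_2)$, and the energy is finite because $T\mathbb Au_0=0$. All terms of $\Pi u_0$ are positive, and $|x'-y_j|^{-\gamma}$ is not in $L^q$ near $y_j$. This proves (17).

In case (b), let
$$u_0(x')=\sum_j2^{-j}\frac{x'-y_j}{|x'-y_j|^{n-1}}.$$
The series converges in $L^1_{\rm loc}$. In $\mathbb R^{n-1}$ we have
$$\operatorname{curl}'u_0=0,\qquad\operatorname{div}'u_0=|\mathbb S^{n-2}|\sum_j2^{-j}\delta_{y_j}.$$
The energy is finite, because $f^\infty(z)=|z|$ when $Tz=0$.

Let $\psi\ge0$ be a test function in the unit ball of $\mathbb R^{n-1}$ with $\psi(0)=1$. Test the divergence with $\psi((x'-y_j)/\delta)$. Since $q'=n-1$, Hölder's inequality gives
$$2^{-j}|\mathbb S^{n-2}|\le\|u_0\|_{L^q(B_\delta(y_j))}\|\nabla\psi\|_{L^{n-1}}\qquad\text{for all }\delta>0.$$
If $u_0$ were in $L^q$ near $y_j$, the right side would tend to $0$ with $\delta$. This proves (17).

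**The minimiser.** Minimise $f(\mathbb Au_0+\mathbb A\varphi)(Q_2)$ among all $\varphi\in L^1(\mathbb R^n;\mathbb R^N)$ supported in $\overline Q$ for which $\mathbb A\varphi$ is a finite measure. The infimum is finite by (17).

Since $f(z)\ge|z|$, the measures $\mathbb A\varphi_k$ are bounded along a minimising sequence. By Lemma 2(iv) and (v), a subsequence of $\varphi_k$ converges in $L^1$ to an admissible $\varphi$, and $\mathbb A\varphi_k\to\mathbb A\varphi$ weakly\*. For a nonnegative lower semicontinuous convex integrand, $\sigma\mapsto f(\sigma)(Q_2)$ is weakly\* lower semicontinuous [AFP, Theorem 2.34]. So $\varphi$ attains the minimum, and $u=u_0+\varphi$ is a local minimiser in $Q$.

We have $f(z)\ge|Tz|^q$, and $f^\infty(z)=\infty$ whenever $Tz\ne0$. Finiteness of the energy therefore gives
$$\partial_n(\Pi\varphi)=T\mathbb Au\in L^q(Q_2).$$
Since $\varphi$ vanishes outside $\overline Q$, integration in $x_n$ shows that $\Pi\varphi\in L^q(Q)$. By (17), $\Pi u=\Pi u_0+\Pi\varphi$ belongs to $L^q(D)$ for no nonempty open $D\subset Q$. ∎

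**Remark.** If $p>1$ and $q\ge2$, the integrand above also satisfies
$$c(1+|z|^2)^{\frac{p-2}2}\,\mathrm{Id}\le f''(z)\le C(1+|z|^2)^{\frac{q-2}2}\,\mathrm{Id}.$$
For these exponents, (2) is therefore also the exact range for partial regularity under two-sided Hessian bounds. For $q<2$ our example violates the upper Hessian bound, and we make no sharpness claim for that smaller class.
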